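\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,microtype,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\UU}{\mathbb U}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

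\title[The sharp bound for the second Betti number]{The Sharp Bound for the Second Betti Number of Symplectic Varieties Fibred over Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $b_2(X)\le24$ for every primitive symplectic variety $X$ with a Lagrangian fibration over projective space. The dimension, the singularities of $X$, the polarization type and the singular fibres are arbitrary, and the bound is attained. It extends to many weighted projective bases. With the recent theorems on the existence and the bases of Lagrangian fibrations, it applies to all compact irreducible hyperk\"ahler manifolds. The main new tool is an inequality for the discriminant, obtained by integrating the symplectic volume form over intersections of theta divisors.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{primitive symplectic variety} of dimension $2n$ is a normal compact K\"ahler variety $X$ with rational singularities such that $H^1(X,\cO_X)=0$ and $H^0(X_{\mathrm{reg}},\Omega^2)$ is generated by a symplectic form~\cite{BL}. The smooth ones are the irreducible holomorphic symplectic (IHS) manifolds. In dimension at least four, the known smooth deformation types $\mathrm{K3}^{[n]}$, $\mathrm{Kum}_n$, $\mathrm{OG6}$ and $\mathrm{OG10}$ have $b_2=23,7,8$ and $24$. Quotients and relative Prym varieties provide many more singular examples.

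Guan~\cite{Guan} proved $b_2\le23$ for IHS fourfolds, and Fu and Menet~\cite{FM} extended this to orbifolds. Fu, Wang, Wang and Zheng~\cite{FWWZ} obtained the same bound for IHS sixfolds. For IHS manifolds of higher dimension, Fu, Wang and Zheng proved $b_2\le8n+13$ when $n\ge5$~\cite{FWZ1}, and then $b_2\le23$ when $n\ge10$~\cite{FWZ2}. The latter paper also reports an unpublished uniform bound of Liang and Zhang. Engel and Marquand~\cite{EMa} have announced that every IHS manifold with $b_2\ge5$ is of a known type; their note gives an outline and does not claim to be a complete proof.

The proofs in~\cite{FWZ1,FWZ2} start from a Lagrangian fibration over $\PP^n$ with smooth total space. We obtain the optimal uniform bound, in all dimensions and without smoothness.

\begin{theorem}\label{thm:main}
Let $X$ be a primitive symplectic variety with a Lagrangian fibration over $\PP^n$. Then
\[
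 b_2(X)\le24.
\]
The same holds if $X$ is projective and the base is a well-formed weighted projective space in which some weight occurs at least twice and divides no larger weight.
\end{theorem}

Equality holds for $\mathrm{OG10}$. The second statement applies to the singular $42$-dimensional variety of Liu, Liu and Xu~\cite{LLX}, which is fibred over $\PP(1^{15},2^6,3)$. Their lower bound $b_2\ge24$ is therefore an equality.

An IHS manifold with $b_2\ge5$ deforms to one with a Lagrangian fibration by Engel and Mauri~\cite{EM}, and the base is $\PP^n$ by~\cite{OAI,Liu}; see~\cite[\S1 and \S2.1]{FWZ2} for independent proofs of the required input. This gives the following consequence.

\begin{corollary}
Every IHS manifold satisfies $b_2\le24$.
\end{corollary}

The proof has two halves. As in~\cite{FWZ1,FWZ2}, let $V$ be the first cohomology of the fibres and $\kappa$ its ramification on a general line $L$. Let $r$ be the rank of the part $W$ of $IH^1(L,V)$ that varies with $L$. Then
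\[
 b_2(X)-2\le\kappa-4n-r .
\]
The monodromy of $W$ preserves a root system. When it is simply laced, we prove $\kappa\le6n+18$, which is an equality for $\mathrm{K3}^{[n]}$ and $\mathrm{OG10}$. This inequality and its variants use only data in codimension one on the base, so the singularities of $X$ play no role. The resulting slope $6+12/(n+1)$ is that of Mumford's divisor~\cite{Mum}; see~\cite{Saw} for the discriminant degree in the smooth case.

It remains to treat small $r$. We use the evaluation maps of~\cite{FWZ2} and follow their strategy of recovering a surface from cup product relations. Their argument leaves out $n\le9$, where exceptional root systems can occur. We exclude these by an integrality argument and a second volume inequality.

\begin{remark}
We do not prove the bound for all primitive symplectic varieties. The basic case left open is the base $\PP(1,\dots,1,2)$. Its rational curves of least degree all pass through the vertex, so there is no family of them through a general point on which to define evaluation maps.
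\end{remark}

\section{Reduction to a variation of Hodge structure}

\subsection{Special variations}
A \emph{variation} on a normal projective variety $B$ means a polarizable rational variation of Hodge structure $V$ of types $(1,0),(0,1)$, with an invariant lattice, on a smooth dense open set $j\colon U\to B$. Put $E=V^{1,0}$. A polarization $\langle\ ,\ \rangle$ identifies $V$ with its dual, and a lattice defines an abelian scheme $A\to U$.

Near a general point of a divisor $z=0$, pass to a cover with unipotent monodromy. The canonical extension $\cE$ of $E$ has a frame $e_i$ such that the sections $z^{-\mu_i}e_i$, with $0\le\mu_i<1$, descend. They generate an extension $E^+$ of $E$. Its dual consists of the sections of $E^*$ of bounded Hodge norm. On a curve $C$ we have $IH^1(C,V)^{2,0}=H^0(K_C\otimes E^+)$ by~\cite{Zuc}. The dimension of $IH^1(C,V)$ is at most $20$ if $V$ has rank two and this space has dimension one, by Noether's formula for the associated elliptic surface. We call this the \emph{elliptic bound}.

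Let $T$ be a polarizable rational Hodge structure of weight two with $h^{2,0}=1$ and $\End(T)=\Q$. A morphism $T\to H^1(U,V)$ sends a generator of $T^{2,0}$ to an $E$-valued one-form $\sigma\colon\cT_U\to E$. We also regard $\sigma$ as a two-form on $A$ with $[k]^*\sigma=k\sigma$. Since $T$ has weight two, this form is holomorphic on every smooth compactification. In particular $\sigma$ maps $\cT_B$ into $E^+$ in codimension one. We say that $V$ is a \emph{special variation carrying $T$} if
\begin{enumerate}
\item[(i)] the image of $T$ lies in $H^1(B,j_*V)$;
\item[(ii)] $\sigma\colon\cT_B\to E^+$ is an isomorphism in codimension one.
\end{enumerate}
By (i), the classes of $T$ on a smooth compactification $\bar A\to B$ are supported on boundary divisors, locally over $B$. Their restrictions to fibres therefore have type $(1,1)$, so $\sigma$ vanishes on every subvariety of a fibre.

\begin{proposition}\label{prop:model}
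Let $f\colon X\to B$ be as in Theorem~\ref{thm:main}, with $b_2(X)\ge5$. Then some special variation on $B$ carries a Hodge structure $T$ of dimension $b_2(X)-2$.
\end{proposition}
\begin{proof}
The fibration extends over the locally trivial deformations of $X$ that preserve the pullback of an ample class of $B$~\cite[Appendix~A]{EFGMS}. Pass to a nearby projective member of Picard number two with very general period. Its transcendental part $T$ has the required dimension, and $\End(T)=\Q$.

The base does not change. For $\PP^n$ this is rigidity. In the weighted case we use a projective family. The $\Q$-Cartier divisor $f^*\cO(1)$ deforms, because a multiple does and the smooth loci form a topologically trivial family. Sections of its multiples lift by Koll\'ar's torsion-freeness theorem~\cite{Kol}, so its section ring remains polynomial with the same weights.

The general fibre of $f$ is an abelian variety, and all fibre components are Lagrangian~\cite{Sch}. Hence $T$ restricts to zero on every fibre, and the Leray spectral sequence gives (i) for $V=R^1f_*\Q|_U$. Over $U$ the map $\sigma$ is an isomorphism. Its inverse transpose sends $d\varphi$ to the contraction of the Hamiltonian field of $\varphi$ with the polarization in $H^1(\Omega_X^1)$. For a local function $\varphi$ on $B$, this field is a derivation of the normal variety $X$, so the contraction is a section of $R^1f_*\cO_X$. This sheaf is $(E^+)^*$ in codimension one, by rationality of the singularities and~\cite[II, Theorem~2.6]{Kol}. This proves (ii).
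\end{proof}

For a subvariety $B'\subset B$, the sheaf $j_*V$ is a variation of mixed Hodge structure of weights $0,1$ on a dense open subset of $B'$. Let $V_{B'}$ be the nonconstant part of its weight-one quotient.

\begin{lemma}\label{lem:restrict}
Let $V$ be special and let $B'\subset B$ be isomorphic to $\PP^k$, with $k>0$. If $\rk V_{B'}\le2k$, then $V_{B'}$ is a special variation carrying $T$. The rank condition holds in the following cases:
\begin{enumerate}
\item $B'$ is a hyperplane in $\PP^n$ with nontrivial local monodromy;
\item $B'$ is the coordinate subspace of a repeated weight as in Theorem~\ref{thm:main}.
\end{enumerate}
\end{lemma}
\begin{proof}
Restriction gives $T\to H^1(B',j_*V|_{B'})$, hence a morphism satisfying (i) for $V_{B'}$ and a form $\sigma'$. Nothing is lost in the constant part, since $H^1(\PP^k)=0$.

Use $\sigma$ to view local one-forms on $B$ as sections of $E^*$. Their Hodge norms are plurisubharmonic and, by (ii), bounded in codimension one. They are therefore locally bounded everywhere. Take an alteration of $B$ with unipotent monodromy along a normal crossing boundary, one component $D$ of which dominates $B'$. Boundedness says that $\sigma^{-1}$ extends to a map from $\cE$ to the Zariski tangent spaces of $B$. The pullback of $V_{B'}$ is a summand of the weight-one limit along $D$, so its extended Hodge bundle lies in $\cE|_D$. The pullback of $\sigma'$ is $\sigma|_D$. Thus $\sigma'$ has a bounded left inverse. By the rank assumption this is an inverse, which proves (ii).

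In case (1), the weight-one quotient of the invariants has even rank less than $2n$. In case (2), work in a chart $\CC^n/\mu_w$ at a general point $b\in B'$, where $w$ is the repeated weight. An element of $(j_*V)_b$ defines an invariant holomorphic one-form on the chart. By boundedness on the chart, its image in $V_{B'}^{0,1}$ depends only on the value of this form at $b$. The invariant covectors at $b$ form a space of dimension $k$.
\end{proof}

It now suffices to show that $\dim T\le22$ for every special variation on a projective space. \emph{From here on we suppose that $t=\dim T\ge23$, and we choose a special variation $V$ carrying $T$ on $\PP^n$ with $n$ minimal.} The elliptic bound gives $n\ge2$. Let $\Delta$ be the union of the divisors with nontrivial local monodromy. By Lemma~\ref{lem:restrict}, it contains no hyperplane.

\subsection{Local monodromy on a general line}
Let $L$ be a general line and $S=L\cap\Delta$. For $p\in S$, let $M_p$ be the local monodromy and $\mu_p$ the sum of the exponents $\mu_i$. Put $\kappa_p=\rk(M_p-1)$ and $\kappa=\sum\kappa_p$.

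The form $\sigma$ sends vector fields tangent to $\Delta$ into $\cE$. On the boundary their images lie in the Hodge bundle of the abelian part, because $\sigma$ has no pole on $\bar A$. They span a subbundle of corank one in $E^+$. So the number of nonzero $\mu_i$, plus the toric rank of the unipotent part of $M_p$, equals one. Therefore $M_p$ is a transvection, or it is the identity off a plane on which its eigenvalues have order $2,3,4$ or $6$.

Since $E^+|_L=\cO(2)\oplus\cO(1)^{n-1}$, the variation has no invariants on $L$, and its semistable Hodge degree is
\begin{equation}\label{eq:h}
 h=n+1-\textstyle\sum_p\mu_p\ge0 .
\end{equation}
The space $IH^1(L,V)$ has dimension $\kappa-4n$, has $h^{2,0}=1$, and contains $T$. As $L$ varies, its nonconstant part $W$ has type $(1,1)$. Thus $W$ has a positive definite form $(\ ,\ )$ and a finite monodromy group $H$. With $r=\rk W$, we get
\begin{equation}\label{eq:basic}
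 t\le\kappa-4n-r .
\end{equation}
Not every $M_p$ has eigenvalue $-1$, since otherwise \eqref{eq:h} gives $\kappa\le4n+4$.

\begin{lemma}\label{lem:irr}
The local system $V$ is absolutely irreducible.
\end{lemma}
\begin{proof}
The flat endomorphisms of $V_\CC$ form a semisimple algebra with a Hodge grading. Those of type $(0,0)$ act by scalars on $E$ and on $\bar E$, because $\cT_{\PP^n}$ is simple. If the algebra is not $\CC$, its $(0,0)$-part is not $\CC$ either, so $E$ is a flat irreducible summand. If $E\cong\bar E$, all $M_p$ have eigenvalue $-1$. Otherwise $\End(V)$ is an imaginary quadratic field, and it acts on $T$. Both are impossible.
\end{proof}

\subsection{The Radon transform and the root system}\label{sec:radon}
Let $P\subset\PP^n$ be a general plane. The Radon transform is an equivalence between perverse sheaves on $P$ and on $P^\vee$, modulo constant ones~\cite{Bry}. It identifies the vanishing cycles along a curve of degree at least two with those along the dual curve, and multiplies their monodromy by $-1$.

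Some $M_p$ does not have eigenvalue $-1$, so the simple transform of $IC(V|_P)$ has full support and equals $IC(W)$. Hence $W$ is nonzero and absolutely irreducible. As $H$ is finite, no $M_p$ has eigenvalue $-1$.

Explicitly, on a line nearly tangent to $\Delta$, join the two nearby punctures by a short arc $\gamma$. Let $M$ be their local monodromy and $g\in H$ the monodromy around the tangent line. Then $v\mapsto\gamma\otimes v$ is an isomorphism $\im(M-1)\to\im(g-1)$ taking $-M$ to $g$. We name the possibilities as follows.
\begin{center}
\begin{tabular}{llll}
\toprule
Type & $M$ & $\mu$ & $g$\\
\midrule
I & transvection & $0$ & reflection\\
II & order $6$ & $\ge1/6$ & plane rotation of order $3$\\
III & order $4$ & $\ge1/4$ & plane rotation of order $4$\\
IV & order $3$ & $\ge1/3$ & plane rotation of order $6$\\
\bottomrule
\end{tabular}
\end{center}
We call types II--IV \emph{additive}. In the other direction, $V_x$ is the nonconstant part of $IH^1(x^\perp,W)$, where $x^\perp\subset P^\vee$ is the pencil of lines through $x$. The same description by arcs holds there.

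Fix an invariant lattice $\Lambda\subset V$ with integral polarization. At a point of type I write
\begin{equation}\label{eq:kd}
 M_p-1=\pm\frac{k_p}{d_p}\langle v,\cdot\rangle v,
 \qquad v\in\Lambda\text{ primitive},\quad\langle v,\Lambda\rangle=d_p\Z .
\end{equation}
Let $\nu_p$ be the least nonzero value of $|\langle u,M_pu\rangle|$ on $\Lambda$. It equals $k_pd_p$ in type I. In the additive types it is the covolume of the projection of $\Lambda$ to $\im(M_p-1)$. In all cases $\langle(M_p-1)\Lambda,\Lambda\rangle\subset\nu_p\Z$.

Let $W_\Lambda$ be the intersection of $W$ with the image of $H_1(L\setminus S,\Lambda)$. For $u$ attaining $\nu_p$, the class $\alpha_p=\gamma\otimes(M_p-1)u$ is represented by a figure eight. Hence
\[
 \alpha_p\in W_\Lambda,\qquad(\alpha_p,\alpha_p)=2\nu_p,\qquad(\alpha_p,W_\Lambda)\subset\nu_p\Z .
\]
So $H$ and the reflections in the $\alpha_p$ generate a finite group $\widetilde H$ preserving $W_\Lambda$. Its reflections define an invariant crystallographic root system $\Phi$ that spans $W$. The group $H$ permutes the components of $\Phi$ transitively, and each $g$ lies in the Weyl group of $\Phi\cap\im(g-1)$.

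\section{Upper bounds for the ramification}

\subsection{Volumes of cycles of codimension two}
Let $\Lambda$ be any invariant lattice with integral polarization $\theta$, and let $A$ have first homology $\Lambda$. Pass to a finite Galois cover $\widetilde B\to\PP^n$ with a level structure of very divisible level. We write $o(1)$ for terms that tend to zero as the level grows. Degrees of divisors on $\widetilde B$ are normalized so that the hyperplane class $\ell$ has degree one.

After deleting a set of codimension two from $\widetilde B$, we have Mumford's smooth model $\cA$ of $A$~\cite{FC}. It is an abelian scheme except over the divisors of type I. Over such a divisor $\widetilde\Delta$, of ramification index $e$, it is a cycle of $m=ek_p$ components $C_i$. Each $C_i$ is a $\PP^1$-bundle. Let $\cL$ be the symmetric $\Q$-line bundle of class $\theta$ that is trivial on the zero section and has degree $d_p/m$ on the ruling of each $C_i$.

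For a cycle $\Gamma$ of codimension two, put
\[
 \vol(\Gamma)=c\int_\Gamma(\sigma\wedge\bar\sigma)^{n-1},\qquad c>0.
\]
This is nonnegative on effective cycles. On a compactification it vanishes on cycles over the deleted set, since $\sigma$ vanishes on fibres. It therefore factors through $CH^2(\cA)$. The function $D\mapsto\vol(\cL\cdot D)$ on divisor classes of $\widetilde B$ is Galois invariant, hence a positive multiple of the degree. Choose $c$ so that it equals the degree.

\begin{lemma}\label{lem:vol}
Let $Z,Z'$ be horizontal divisors that are $\Q$-linearly equivalent to $\epsilon\cL,\epsilon'\cL$ on the generic fibre. Suppose that over each point $p$ of type I, their degrees on the rulings are divided equally among the same $b_p$ equally spaced components. Then
\[
 \frac{\vol(ZZ')}{\epsilon\epsilon'}=\frac{\vol(\cL Z)}{\epsilon}+\frac{\vol(\cL Z')}{\epsilon'}
 -\sum_{p\text{ of type I}}\frac{k_pd_p}{12b_p^2}+o(1).
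\]
\end{lemma}
\begin{proof}
On $C_i$, the form $\sigma$ comes from the base of the ruling. So all double loci $C_iC_{i+1}$ have the same volume $v$, and $\vol(DC_i)$ is $v$ times the degree of $D$ on the ruling. Taking $D=\cL$ gives $d_pv=\deg\widetilde\Delta$.

Multiplication by $2$ extends to the blow-up of the double loci. There $[2]^*\cL$ is $4\cL$ minus $d_p/m$ times the exceptional divisors. Since $[2]$ has degree $4^n$ and $[2]^*\sigma=2\sigma$, we obtain $4\vol(\cL^2)=16\vol(\cL^2)+o(1)$. Hence $\vol(\cL^2)=o(1)$.

Up to a divisor from the base, $Z/\epsilon-\cL$ and $Z'/\epsilon'-\cL$ equal the same combination $-\sum\psi_iC_i$. Their product has volume $-\sum(\psi_{i+1}-\psi_i)^2v$. Between consecutive distinguished components, the differences $\psi_{i+1}-\psi_i$ run linearly from about $-d_p/2b_p$ to $d_p/2b_p$. Each $\widetilde\Delta$ thus contributes about $-mvd_p^2/12b_p^2$. Summing gives the formula.
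\end{proof}

\subsection{Theta divisors}
Give a point of type I the weight $w_p=k_p/d_p$. At an additive point put $w_p=12\mu_p$ if $\Lambda\cap\im(M_p-1)$ is unimodular, and $w_p=6\mu_p$ otherwise.

\begin{proposition}\label{prop:theta}
If $\Lambda$ is not unimodular, then $\sum w_p\le6(n+1)$. If $\Lambda$ is unimodular, then $\kappa\le\sum w_p\le6n+18$.
\end{proposition}
\begin{proof}
By the theta transformation formula, the classical theta functions of the polarization are sections of $\cL\otimes(\det\cE)^{1/2}$. Let $\vartheta$ be a general constant linear combination of them, and $\Theta$ the horizontal part of its divisor.

Near a point of type I, in a toric coordinate $u$ with period $z^{k_p}$, we have
\[
 \vartheta=\sum_j z^{w_pj^2/2}u^j\vartheta_j .
\]
Here $j$ runs over $\Z$ or $\Z+\frac12$, and no $\vartheta_j$ vanishes identically on $z=0$. Where $|u|=|z|^y$, the normalized order of $\vartheta$ is $\min_j\frac{w_p}2(j+y/w_p)^2$. This function has $d_p$ equally spaced corners in a period, and its mean is $w_p/24$ (compare the tropical moments of~\cite{dJS}). So $b_p=d_p$ and $\vol(\cL\Theta)=h/2-\sum_{\mathrm I}w_p/24+o(1)$. By Lemma~\ref{lem:vol},
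\begin{equation}\label{eq:theta2}
 \vol(\Theta^2)=h-\tfrac16\textstyle\sum_{\mathrm I}w_p+o(1).
\end{equation}

Suppose $\Lambda$ is not unimodular. The linear system on the generic fibre has no fixed component, since the fixed part would split off a principally polarized factor~\cite[Theorem~4.3.1]{BiL}, contrary to Lemma~\ref{lem:irr}. A second general theta function therefore cuts an effective cycle of class $\Theta^2$ on $\Theta$.

Suppose $\Lambda$ is unimodular. A general section of $\Omega^1_{\PP^n}(2)=(E^+)^*(2)$ acts on $\cA$ as a twisted vertical vector field. It is not tangent to any component of the reduced divisor $\Theta$. The derivative of $\vartheta$ along it cuts an effective cycle of class $\Theta(\Theta+2\ell)$, and $\vol(\Theta\ell)=1$.

Consider an additive point with $w_p=12\mu_p$. The limit fibre is a polarized product $F\times A'$, where $F$ is an elliptic curve. By equivariance under $M_p$, the off-diagonal periods and the $F$-component of our vector field vanish modulo $z^{\mu_p}$. In both cases the effective cycle therefore contains the component $\Gamma=\{\mathrm{pt}\}\times A'$ of $\Theta\cap\widetilde\Delta$ with multiplicity at least $e\mu_p$. The other components of $\Theta\cap\widetilde\Delta$ are $F$-invariant. They have volume zero, since $F$ lies in the kernel of $\sigma$ over $\widetilde\Delta$. Thus $\vol\Gamma=\deg\widetilde\Delta$, and $p$ contributes at least $\mu_p$ to the volume of the cycle. Together with \eqref{eq:h} and \eqref{eq:theta2}, this gives both bounds for $\sum w_p$.

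Finally, let $\Lambda$ be unimodular. In type I we have $d_p=1$, so $w_p\ge1$. At an additive point let $d$ be the covolume of $\Lambda_p=\Lambda\cap\im(M_p-1)$. Then $\Lambda$ projects onto $d^{-1}\Lambda_p$, which $M_p-1$ maps into $\Lambda_p$. So $d^2$ divides $\det(M_p-1|\Lambda_p)\le3$. Hence $d=1$ and $w_p\ge2$.
\end{proof}

\subsection{The lattices of a root system}
Let $\Psi$ be an $H$-invariant root system spanning $W$, such that each $g$ lies in the Weyl group of $\Psi\cap\im(g-1)$. Scale the form so that the short roots have norm $2$ and the long roots norm $2\tau$, with $\tau\in\{1,2,3\}$. Let $R$ be the root lattice.

Polarize $V$ by its embedding in $IH^1(x^\perp,W)$. Let $\Lambda(\Psi)\subset V$ be generated by the cycles $\gamma\otimes\beta$, for $\beta\in R\cap\im(g-1)$, and their monodromy conjugates. The root lattices of rank at most two satisfy $R\cap\im(g-1)\subset(g-1)R^*$. So each generator is also represented by a figure eight with coefficients in $R^*$, and the polarization on $\Lambda(\Psi)$ is integral.

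\begin{proposition}\label{prop:upper}
If $\Lambda(\Psi)$ or $\Lambda(\Psi^\vee)$ is unimodular, then $\kappa\le6n+18$. Otherwise
\[
 \kappa\le\frac{12\tau}{\tau+1}(n+1).
\]
In the latter case, if $\Psi$ has type $C_r$, then also $\kappa\le6(n+1)+\delta/2$. Here $\delta$ counts the points of $S$ for which $g$ is a long reflection or has order four.
\end{proposition}
\begin{proof}
If $g$ is the reflection in a root $\beta$, the Picard--Lefschetz formula gives $M-1=\pm\frac{2}{(\beta,\beta)}\langle v,\cdot\rangle v$ with $v=\gamma\otimes\beta$. So $w_p\ge1$ for short roots and $w_p\ge1/\tau$ for long roots. If $g$ has order three and its plane contains a short $A_2$, the cycles of two simple roots have intersection number $\pm1$, so $w_p\ge2$.

Passing to $\Psi^\vee$ exchanges long and short roots; call the new weights $w'_p$. We get $w_p+w_p'\ge(1+1/\tau)\kappa_p$ in types I and II. Types III and IV require $\tau=2$ and $\tau=3$, and the same inequality follows from $w_p,w'_p\ge6\mu_p$. For $C_r$ every $A_2$ is short, so $w_p\ge\kappa_p$ except at the $\delta$ points, where $w_p\ge\kappa_p-\frac12$. Now apply Proposition~\ref{prop:theta}.
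\end{proof}

\subsection{Divisors swept out by sections}
Return to the lattice $\Lambda$ and the intersection form of \S\ref{sec:radon}. A class $s\in W_\Lambda$ is a Hodge class, so it defines a section over $L$ of the identity component of the N\'eron model. Its canonical height is $(s,s)/2$. As $L$ varies, these sections and their negatives sweep out a subvariety $Z_s\subset A$.

\begin{lemma}\label{lem:swept}
Let $s,s'\in W_\Lambda$ have different norms. If $Z_s$ and $Z_{s'}$ are divisors, then $(s,s)+(s',s')\ge\frac16\sum\nu_p\kappa_p$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:irr}, the two divisors have classes $\epsilon\theta$ and $\epsilon'\theta$ on the generic fibre. The sections are rational curves, so $\sigma$ on $Z_s$ comes from their parameter space. Hence $\vol(\cL Z_s)/\epsilon=(s,s)/2$. These curves are the leaves of $\ker\sigma$ on $Z_s$. As the heights differ, $Z_s$ and $Z_{s'}$ have no common component.

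A divisor of positive volume in the normalization of $Z_s$ meets the general section. In type I, the whole degree of $Z_s$ therefore lies on the identity component. So $b_p=1$, and the term subtracted in Lemma~\ref{lem:vol} is $\nu_p/12$.

Over an additive divisor, let $\Gamma$ be the family of abelian subvarieties fixed by $M_p$. It is the only component of $Z_s\cap\widetilde\Delta$ of positive volume. The others are invariant under the complementary elliptic curve. Intersecting with this curve shows that $\Gamma$ has multiplicity $\epsilon\nu_p$, so $\vol\Gamma=\deg\widetilde\Delta/\nu_p$. Locally our sections are exponentials of sections of $(E^+)^*$. An equivariant fibre coordinate transverse to $\Gamma$ is thus $O(|z|^{\mu_p})$ on every branch of $Z_s$ and $Z_{s'}$. So $\Gamma$ occurs in $Z_sZ_{s'}$ with multiplicity at least $\epsilon\epsilon'\nu_p^2e\mu_p$. The point $p$ contributes at least $\nu_p\mu_p\ge\nu_p\kappa_p/12$ to the left side of Lemma~\ref{lem:vol}.
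\end{proof}

\section{Evaluation maps}\label{sec:eval}

We recall a construction of~\cite[\S3]{FWZ2}. It is stated there for IHS manifolds, but uses only $A\to U$ and $\sigma$.

Let $\widetilde G$ be a smooth projective model of the $H$-cover of the Grassmannian that trivializes $W$. For $s$ in a suitable lattice of $W$, the sections above define rational maps $e_s$ from the universal line over $\widetilde G$ to $A$. They are additive in $s$ and $H$-equivariant. For general $x$, let $\Sigma_x=\PP(E_x)$ be the space of lines through $x$, and $D_x\to\Sigma_x$ the normalized $H$-cover. It is irreducible~\cite[Lemma~3.1]{FWZ2}, and evaluation at $x$ gives $e_s\colon D_x\dashrightarrow A_x$. Put $a_s=e_s^*a$ for $a\in V_x$, and extend this linearly in $s$.

The holomorphic form $e_s^*\sigma$ descends from the universal line to a form $\omega_s$ on $\widetilde G$. The tangent space at a general point is $\CC^2\otimes N$, where $N=E_x/\CC\xi$ and $\xi$ is the direction of the line. The form $\omega_s$ vanishes on the lines through any given point, so it is given by a symmetric form $Q_s$ on $N$. For $a\in E_x$ we have $a_s=Q_s(a,\cdot)$. In particular $\xi_s$ vanishes at points of $D_x$ over $[\xi]$, and $\rk Q_s=\dim e_s(D_x)$. If $\omega_s=0$ for some $s\ne0$, then all $\omega_s$ vanish and $e_s=e_{gs}$ for all $g\in H$, which is absurd.

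\begin{lemma}\label{lem:rankone}
Suppose $Q_s$ has generic rank one for some $s\in W$. Then there are a nondegenerate surface $Y\subset(\PP^n)^\vee$ and an irreducible rational local system $\UU$ with finite monodromy on an open subset of $Y$, such that $V_x$ is the nonconstant part of $IH^1(Y\cap x^\perp,\UU)$.
\end{lemma}
\begin{proof}
The kernel of $Q_s$ defines a hyperplane containing the line, hence a map $y\colon\widetilde G/H_s\dashrightarrow(\PP^n)^\vee$, where $H_s$ is the stabilizer of $s$. On $D_x$ it is the tangent direction of the curve $e_s(D_x)$, so it is constant on the fibres of $e_s$. Varying $x$ on the line shows that $y$ is constant along $\ker\omega_s$, which has codimension two. A general line lies in one of these hyperplanes, so the image $Y$ is a surface.

Let $Y'\to Y$ come from the Stein factorization of $y$. The form $\omega_s$ descends to $Y'$, and it distinguishes the sheets of $\widetilde G/H_s$ over the Grassmannian. So $\widetilde G/H_s$ is birational to the incidence variety of points of $Y'$ and lines. Thus $W$ is a summand of the permutation local system of $Y'\to P^\vee$. By Radon inversion and the Lefschetz theorem, $V$ is a summand of the first cohomology of the hyperplane sections of $Y'$. Decompose the direct image of $\Q_{Y'}$ on $Y$. The Radon transform of $\PP^n$ preserves simple objects, so we obtain $\UU$. If $Y$ were degenerate, $V$ would be constant on the lines through some point, and $\sigma$ would vanish on them.
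\end{proof}

In this situation $W$ is the nonconstant part of $\bigoplus_{y\in Y\cap L^\perp}\UU_y$.

\begin{lemma}\label{lem:small}
We have $n\ge4$.
\end{lemma}
\begin{proof}
For $n\le3$, Proposition~\ref{prop:upper} gives $\kappa\le6n+18$. By \eqref{eq:basic}, only $n=3$, $r=1$ is possible. Then $\omega_s^2$ descends to the Grassmannian and vanishes, so Lemma~\ref{lem:rankone} applies. As $r=1$, the surface $Y$ is a quadric and $\UU$ is trivial. This gives $V=0$.
\end{proof}

By the proof of~\cite[Proposition~2.4]{FWZ2}, an absolutely irreducible variation of rank at least eight on $\PP^n$, with local monodromies of types I--IV, has connected algebraic monodromy group $\mathrm{Sp}(V)$. So $A_x$ is simple for very general $x$. It follows that $e_s$ is a morphism on $D_x$~\cite[Lemma~3.3]{FWZ2}. Indeed, a curve in the fibre of its graph over a point above $[\xi]$ would generate $A_x$ and be annihilated by $\xi$.

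We compute in the cohomology of a resolution of $D_x$. Let $\zeta$ be the hyperplane class of $\Sigma_x$, and let $u$ run over an orthonormal basis of $W_{\mathbb R}$. Normalize so that $a\mapsto\sum_ua_u\otimes u$ restricts on pencils to the polarized embedding $V_x\subset IH^1(x^\perp,W)$. Since $H^2(D_x)^H=\Q\zeta$,
\begin{equation}\label{eq:R2}
 \textstyle\sum_ua_ub_u=\langle a,b\rangle\,\zeta .
\end{equation}

By~\cite[Proposition~3.5]{FWZ2}, the local system $IH^3(\Sigma_x,W)$ is a summand of the sum of $V$ and a constant system. This holds for any variation, by the decomposition theorem and the blow-up formula for the diagonal of $\PP^n\times\PP^n$. The copy of $V$ is $a\mapsto(s\mapsto\zeta a_s)$.

Let $\phi\colon W\to W^{\otimes3}$ be $H$-equivariant. Write $\phi_s(a,b,c)$ for the image of $\phi(s)$ under $s_1\otimes s_2\otimes s_3\mapsto a_{s_1}b_{s_2}c_{s_3}$. The invariant theory of $\mathrm{Sp}(V)$ gives constants $\lambda,\lambda'$ such that
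\begin{equation}\label{eq:R3}
 \phi_s(a,b,c)=\lambda\zeta c_s,\qquad\phi_s(a,b,a)=\lambda'\zeta a_s,\qquad\phi_s(a,a,a)=0,
\end{equation}
whenever $\langle a,b\rangle=1$ and $c$ is orthogonal to $a,b$.

We shall take $a,c\in E_x$ and $b$ proportional to $\bar a$. Recall that a holomorphic $j$-form $\beta$ with $\int\beta\bar\beta\zeta^{n-1-j}=0$ vanishes. At a general point of $D_x$, define a product $N\times N\to W_\CC$ by $(v\cdot v',s)=Q_s(v,v')$. Then \eqref{eq:R2} and $\zeta^{n-1}\ne0$ give the following.
\begin{enumerate}
\item[(A)] For general $a\in N$, the map $v\mapsto a\cdot v$ is injective.
\item[(B)] The form $(v_1\cdot v_2,v_3\cdot v_4)$ is totally symmetric.
\end{enumerate}

\begin{lemma}\label{lem:block}
Let $W=\bigoplus W_i$ be an orthogonal decomposition permuted by $H$, possibly with one summand. If $\dim W_i\le n-2$, then $Q_s$ has rank one for $0\ne s\in W_i$.
\end{lemma}
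\begin{proof}
Let $\eta=\sum a_ub_u$, summed over an orthonormal basis of $W_i$. For $s\in W_i$, \eqref{eq:R3} gives $\eta a_s=\lambda'\zeta a_s$ and $\eta c_s=\lambda\zeta c_s$. We have $\eta^{\dim W_i}a_s=0$, whereas $\zeta^{n-2}a_s\ne0$. So $\lambda'=0$ and $\eta^2=0$. Then $\lambda^2\zeta^2c_s=0$, and $\lambda=0$ because $n\ge4$. Thus $\int\eta c_s\bar c_s\zeta^{n-3}=0$, which gives $a_s\wedge c_s=0$ for all $a,c\in E_x$.
\end{proof}

\section{The case of a surface}

\begin{proposition}\label{prop:surface}
No $Q_s$ with $s\in W$ has generic rank one.
\end{proposition}
\begin{proof}
Otherwise take $Y,\UU$ as in Lemma~\ref{lem:rankone}. The universal hyperplane section is a projective bundle over $Y$, so $T\subset IH^2(Y,\UU)$. Let $\cK$ be the sheaf of square-integrable $\UU$-valued two-forms, and let $\omega\in H^0(\cK)$ span $T^{2,0}$. A pencil embeds $H^0(\cK)$ in $IH^1(L,V)^{2,0}$, so $h^0(\cK)=1$. By adjunction, $H^0(\cK(1))/H^0(\cK)\cong E_x$. Counting dimensions gives
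\begin{equation}\label{eq:adj}
 H^0(\cK(1))=\{x\omega: x\text{ a linear form}\}.
\end{equation}

\emph{Step 1: degenerate surfaces.} Consider a fibration of a model of $Y$ over a curve, with general fibre $F$. If $IH^1(F,\UU)$ has rank two, the elliptic bound gives $t\le20$. So there is a form $\eta\in IH^{1,0}(F,\UU)$ such that $\eta/\omega$ is nonconstant on $F$. The extended Hodge bundle of this fibration is nef. Hence $\eta$ extends to a section of $\cK(F_1+F_2)$, for general fibres $F_1,F_2$. By \eqref{eq:adj}, each linear form $x$ vanishing on $F_1\cup F_2$ satisfies $\eta/\omega=x'/x$ for some linear form $x'$. If $x$ vanishes on a third general fibre, so does $x'$.

Suppose that the spans of the fibres contain a fixed linear space $\Pi$ as a hyperplane, with $\dim\Pi\le n-4$. Choose $x$ through three general fibres. Then $x$ and $x'$ both vanish on $\Pi$, so $x'/x$ is constant on $F$, a contradiction. In particular $Y$ is not a cone.

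Nor is $Y$ the tangent surface of a curve. Otherwise a pole of $\eta/\omega$ would lie in the span of any two general tangent lines. By Terracini's lemma, projection from that point would give a plane curve, contrary to $n\ge4$.

So $Y$ is not developable, and its dual is a hypersurface. The corresponding element $g$ exchanges two copies of $\UU$. By the table in \S\ref{sec:radon}, $\UU$ has rank one.

\emph{Step 2: numerical reductions.} Let $\widehat Y$ be a smooth equivariant model of the cover trivializing $\UU$, mapping to $Y$. If $p_g(\widehat Y)=1$, Noether's formula on its minimal model gives $t\le21$. So the cover has degree two, with involution $\iota$, and a resolution of $Y$ has $p_g>0$. Thus $Y$ is not uniruled, and $r=\deg Y\ge2n-2$ by Clifford's theorem.

The group $H$ consists of signed permutations, so Proposition~\ref{prop:upper} applies with $\Psi=C_r$. The bound $\kappa\le6n+18$ would give $t\le20$. Hence the other two bounds hold. The first gives $t\le2n+10$, so $n\ge7$.

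Let $b$ be the degree of the branch curve of $\UU$ on the normalization of $Y$. The points counted by $\delta$ come from curves dual to components of its projection to $P^\vee$. So $\delta\le b(b-1)$ and $t\le8+b(b-1)/2$, which forces $b\ge6$. Let $q=h^{1,0}(\widehat Y)^-$, and let $g_Y$ be the geometric genus of a hyperplane section of $Y$. Then
\[
 2n+2q=2g_Y-2+b\ge r+b\ge2n+4,
\]
so $q\ge2$. Let $\varphi\colon\widehat Y\to J$ be the anti-invariant part of the Albanese map, with $\dim J=q$.

\emph{Step 3: curves over points and lines.} Let $\Pi\subset Y$ be a point or a line. Let $k$ be the dimension of the subvariety of $J$ generated by the Jacobians of the curves of $\widehat Y$ over $\Pi$. We claim that $k\le\dim\Pi$.

By Step 1, and since $Y$ is not ruled, projection from $\Pi$ is generically finite. So the normalized moving part $C'$ of a general hyperplane section through $\Pi$ satisfies $H^1(\widehat Y)^-\subset H^1(C')^-$. The normalized components of this section contribute a direct sum to the weight-one limit cohomology, so $\dim H^1(C')^-\le2(n+q-k)$. By the local invariant cycle theorem, $\rk V_{\Pi^\perp}\le2(n-k)$. If $k>\dim\Pi$, Lemma~\ref{lem:restrict} contradicts the minimality of $n$.

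\emph{Step 4: the canonical divisor.} Let $C$ be the hyperplane class on $\widehat Y$, so that $C^2=2r\ge24$. Put $K=\operatorname{div}\omega$. By Step 3, $\varphi$ contracts every curve of $C$-degree zero. Let $K_1$ be an irrational component of $K$ with $CK_1>0$, and $y\in K_1$ a general point. By \eqref{eq:adj}, either $y$ is a base point of $|K+C|$, or this system does not separate $y$ from $\iota y$. Reider's theorem~\cite{Rei} gives an effective divisor $D$ through $y$ with $CD\le1$, or with $CD=2$ and $D^2=0$. Curves of degree at most two do not move, since $Y$ is not uniruled. So $D$ contains $K_1$. Hence $K_1$ is a double cover of a line, $D^2=0$, and the other components of $D$ have degree zero.

Suppose there is no such component. Then $\varphi$ contracts $K$. Since $p_g(\widehat Y)\ge2$, the support of $K$ is not negative definite. So $\varphi$ maps onto a curve, and $K$ lies in fibres.

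Otherwise fix $K_1$ and $D$, and divide $J$ by the image of the Jacobian of $K_1$. The quotient is nonzero by Step 3. The induced map contracts $D$, and $D^2=0$. So it maps onto a curve, and $D$ is numerically a multiple of a fibre. The divisor $D'$ of any other such component satisfies $(D+D')^2\le16/C^2<1$ by the Hodge index theorem. Hence $DD'=0$, and again $K$ lies in fibres.

In both cases we have an $\iota$-equivariant elliptic fibration of $\widehat Y$. The elliptic bound gives $t\le20$, a contradiction.
\end{proof}

\section{The remaining root systems}

By Proposition~\ref{prop:surface} and Lemma~\ref{lem:block}, the summands of any orthogonal decomposition of $W$ permuted by $H$ have dimension at least $n-1\ge3$. So the components of $\Phi$ have rank at least $n-1$ and have no canonical orthogonal frame. They therefore have type $A_m$ with $m\ge4$, or $D_4$, $F_4$, $E_6$, $E_7$, $E_8$.

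If $\Phi$ is simply laced, Proposition~\ref{prop:upper} and \eqref{eq:basic} give
\begin{equation}\label{eq:range}
 n-1\le r\le2n-5 .
\end{equation}
So $\Phi$ is irreducible and $n\ge5$. If its components have type $F_4$, then $n\le5$ and $t\le2n+18-r$. Types $D_4$ and $F_4$ thus force $(n,r)=(5,4)$.

We work at a general point of $D_x$, and call $\im Q_s\subset N^*$ the \emph{support} of $s$. By (A), the supports of any spanning set of $W$ span $N^*$.

\subsection{Type $A$}
\begin{lemma}\label{lem:A}
The system $\Phi$ does not have type $A_r$.
\end{lemma}
\begin{proof}
Let $s_0,\dots,s_r$ be the weights of the standard representation, which $H$ permutes up to a common sign. Write $a_i=a_{s_i}$, $Q_i=Q_{s_i}$ and $x_i=a_ib_i$. Applying \eqref{eq:R3} to $\phi(s)=\sum(s,s_i)s_i^{\otimes3}$ gives
\[
 x_jc_j-x_ic_i=\lambda\zeta(c_j-c_i).
\]
If $\lambda\ne0$, multiply by $x_ix_j$. If $\lambda=0$, multiply by $x_i$ and by $x_j$ separately. Either way $\zeta x_ix_j(c_j-c_i)=0$. Since $n\ge5$, it follows that $a_i\wedge a_j\wedge(c_j-c_i)=0$ for all $a,c\in E_x$.

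The forms $Q_i$, $Q_j$ and $Q_i-Q_j$ have rank at least two. So $Q_i$ and $Q_j$ are proportional, or they have the same support of dimension two. The $a_i$ then span a space of dimension at most two, contrary to (A).
\end{proof}

\subsection{Type $E$}
Suppose $\Phi=E_r$, with roots of norm $2$. Then $n\ge6$, and $n\ge7$ if $r=8$. Let $O$ be the set of minimal vectors of the weight lattice. For $r=6,7,8$ it has $54,56,240$ elements, of norm $4/3,3/2,2$. Put $k=2,2,3$ respectively. The set $O$ is a spherical $2k$-design, because it is antipodal and the Weyl group has no harmonic invariants of positive even degree at most $2k$. In particular, a form of degree at most $k$ that vanishes on $O$ is zero.

\begin{lemma}\label{lem:Erank}
The maximum of $\rk Q_s$ over $s\in O$ is $k$.
\end{lemma}
\begin{proof}
Since $n\le r+1\le9$, we have $\kappa\ge4n+23+r>6(n+1)$. So $\Lambda(\Phi)$ is unimodular by Proposition~\ref{prop:upper}. Choose a symplectic basis $a^i,b^i$ of it and set
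\[
 m_j=\frac1{|H|}\sum_{s\in O}\int_{D_x}a^1_sb^1_s\cdots a^j_sb^j_s\,\zeta^{n-1-j}.
\]

These numbers are integers. Indeed, consider the curve in $D_x/H_s$ over a general pencil. There the class $(\gamma\otimes\beta)_s$ is dual to the sum of the lifts of $\gamma$ with the integer coefficients $(\beta,s')$, $s'\in Hs$. By the Lefschetz theorem, the classes $a^i_s,b^i_s$ are integral on a resolution of $D_x/H_s$. The number $m_j$ is a sum of integrals over such resolutions.

For $j\le k$ we may average over the sphere instead of $O$. The formula for its moments and \eqref{eq:R2} give
\[
 m_j=\frac{|O|\,(s,s)^j}{r(r+2)\cdots(r+2j-2)} .
\]
So $m_k=2$ in all three cases.

The class $\eta_s=\sum_ia^i_sb^i_s$ is nef. By $\mathrm{Sp}(V)$-invariance, $I_j=\int\eta_s^j\zeta^{n-1-j}$ is $n!/(n-j)!$ times the integral in the definition of $m_j$. Moreover $I_1/I_0=n(s,s)/r$, by \eqref{eq:R2} and the irreducibility of $W$. The Khovanskii--Teissier inequalities give $I_{k+1}\le I_kI_1/I_0$. Hence
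\[
 0\le m_{k+1}\le\frac{n}{n-k}\cdot\frac{(s,s)}{r}\cdot m_k\le\frac23,\ \frac9{14},\ \frac78
\]
respectively, and $m_{k+1}=0$. Finally, $I_j>0$ exactly when $\rk Q_s\ge j$.
\end{proof}

\begin{lemma}\label{lem:E}
The system $\Phi$ does not have type $E_r$.
\end{lemma}
\begin{proof}
If $N_1\cdot N_2=0$ for subspaces $N_1,N_2\subset N$, then $a\cdot N_1$ and $a\cdot N_2$ are orthogonal by (B). So (A) gives
\begin{equation}\label{eq:orth}
 \dim N_1+\dim N_2\le r .
\end{equation}
We also use that a linear family of quadratic forms of rank at most one has the shape $c(s)m^2$, with $c$ and $m$ linear forms.

Let $r=6$ or $7$. The supports of the vectors of $O$ are planes. Suppose two of them, for $s$ and $s'$, meet only in zero. Then $Q_{s\pm s'}$ has rank four, so $s\pm s'\notin O$. After a change of sign, $\alpha=s-s'$ is therefore a root. Every $u\in O$ with $(u,\alpha)=1$ has $u-\alpha\in O$, so its support lies in that of $\alpha$. These vectors span $W$, which gives $\dim N\le4$, a contradiction.

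So the planes meet pairwise. They do not lie in a space of dimension three, so they share a nonzero vector $l$. On $\ker l$ the $2\times2$ minors of $Q_s$ vanish for $s\in O$, hence identically. Write $Q_s|_{\ker l}=c(s)m^2$. If this family is nonzero, the vectors of $O$ with $c(s)\ne0$ span $W$ and have support $\langle l,m\rangle$, which is impossible. So \eqref{eq:orth} gives $2(n-2)\le r$, contrary to \eqref{eq:range}.

Let $r=8$. Choose a root $\alpha$ with $\rk Q_\alpha=3$, and put $N'=\ker Q_\alpha$, of dimension $n-4\ge3$. Symmetric matrices satisfy
\[
 2\dim(\im Q+\im Q')\le\rk Q+\rk Q'+\rk(Q-Q').
\]
So for each root $\beta$ with $(\alpha,\beta)=1$, the supports of $\alpha$ and $\beta$ span at most four dimensions, and $\rk Q_\beta|_{N'}\le1$. These roots project to the $56$ minimal vectors of $E_7^*$ in $W/\Q\alpha$. Hence $Q_s|_{N'}=c(s)m^2$ for all $s$. If this family were nonzero, we would get $\dim N\le4$ as before. So $N'\cdot N'=0$.

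It follows that the map $N'\to N^*$ defined by $Q_s$ has rank at most one for all roots, hence for all $s$. A linear family of such maps has a common kernel of codimension at most one, or a common image. The first is excluded by (A). So $Q_s(v,\cdot)=m_s(v)\,l$ for $v\in N'$, where $l$ vanishes on $N'$ and $m\ne0$.

If $m_s\ne0$, then $\rk Q_s=2+\rk Q_s|_{\ker l}$. The products of $m_s$ with the $2\times2$ minors of $Q_s|_{\ker l}$ are thus cubics vanishing on $O$. So $Q_s|_{\ker l}$ has rank at most one for all $s$. Then some hyperplane of $\ker l$ has zero product with $\ker l$. By \eqref{eq:orth} we get $2n-5\le8$, contrary to $n\ge7$.
\end{proof}

\subsection{Rank four}
\begin{lemma}\label{lem:F}
The system $\Phi$ does not have type $D_4$ or $F_4$.
\end{lemma}
\begin{proof}
Here $n=5$, $r=4$ and $\kappa\ge47$. The group $H$ preserves no nontrivial orthogonal decomposition of $W$. It is not contained in $\mathrm{SO}(W)$. Otherwise \eqref{eq:R3}, applied to the Hodge star $W\to\bigwedge^3W$, would give $a_s\wedge a_{s'}\wedge a_{s''}=0$ for all $s,s',s''$, contrary to (A).

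Take the class $\alpha=\alpha_p\in W_\Lambda$ with $\nu_p$ minimal, and a vector $\alpha'\in\widetilde H\alpha$ orthogonal to it. If $Z_\alpha$ and $Z_{\alpha+\alpha'}$ were both divisors, Lemma~\ref{lem:swept} would give $\kappa\le36$. So $\det Q_{s_0}=0$ for some nonzero rational $s_0$.

By (A), multiplication by a general $a$ is an isomorphism $N\to W_\CC$. Define $v*v'$ by $a\cdot(v*v')=v\cdot v'$. By (B), this product is commutative and associative, and $Q_{a\cdot w}(v,v')=(a\cdot(w*v),a\cdot v')$. Commuting operators are simultaneously triangular. So $\det Q_s$ is a product of four nonzero linear forms in $s$.

For each factor, take the span of the vectors of $Hs_0$ on which it vanishes. This collection of subspaces does not depend on the general point of the irreducible variety $D_x$, so it is $H$-invariant. Thus some nonzero proper rational subspace has an $H$-orbit of size at most four.

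An orbit of lines or hyperplanes would give an invariant orthogonal frame. So the orbit consists of planes. Let $H'$ be the kernel of the action on it. Then $W$ is isotypic under $H'$, with constituents of dimension at most two.

If they have dimension two, $H'$ is cyclic or dihedral, and its rotations define a complex structure that $H$ preserves up to sign. Then $H\subset\mathrm{SO}(W)$. If they have dimension one, then $H'\subset\{\pm1\}$. Absolute irreducibility forces $H$ to be a Schur cover of $\mathfrak S_4$. Its irreducible representation of degree four is a tensor product of two representations of degree two, and has trivial determinant. Both cases are contradictory.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $b_2(X)\ge25$. Proposition~\ref{prop:model} and Lemma~\ref{lem:restrict} give a special variation on a projective space carrying a Hodge structure of dimension at least $23$. Take one of minimal dimension. Its root system is one of those listed at the start of this section. Lemmas~\ref{lem:A}, \ref{lem:E} and~\ref{lem:F} exclude all of them.
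\end{proof}

\end{document}
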